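\documentclass{amsart}
\usepackage{amssymb,booktabs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\renewcommand\ge{\geqslant}
\renewcommand\le{\leqslant}
\newcommand\cC{\mathcal{C}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\one{\mathbf{1}}

\title[Non-existence of perfect codes in Johnson graphs]{The non-existence of perfect codes of radius at least two in Johnson graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Delsarte conjectured in 1973 that the Johnson graphs contain no non-trivial perfect codes. We prove
this conjecture for every radius $e\ge 2$. For the remaining radius $e=1$ we show that there are at
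most finitely many exceptions, and we bound their length explicitly.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{perfect $e$-code} of a graph is a set of vertices such that the balls of radius $e$ about them
partition the vertex set. The notion comes from the Hamming graphs, and it was carried over to
distance-regular graphs by Biggs \cite{Biggs} and Delsarte \cite{Delsarte}. The parameters of perfect
codes in Hamming graphs over alphabets of prime power order are known (see \cite{Tietavainen}), and
Chihara \cite{Chihara} showed that most of the other classical families have no non-trivial perfect
codes. The Johnson graphs, which are the setting for constant weight codes, have resisted these methods.

The vertices of the \emph{Johnson graph} $J(n,w)$ are the $w$-subsets of an $n$-set, and the distance
between $X$ and $Y$ is $|X\setminus Y|$. For $e\ge1$ there are two kinds of \emph{trivial} perfect
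$e$-code: a single vertex, and a pair of complementary sets when $n=2w$ and $w=2e+1$. It is known as
Delsarte's conjecture \cite{Delsarte} that there are no others.

Bannai \cite{Bannai} and Hammond \cite{Hammond} excluded the cases $n=2w\pm1$ and $n=2w\pm2$, and Roos
\cite{Roos} proved that $n\le (w-1)(2e+1)/e$. Martin \cite{Martin} and Etzion \cite{Etzion} found Steiner
systems inside a hypothetical code and obtained congruences from them. Etzion and Schwartz \cite{ES}
showed that a perfect code is a design of large strength, and used the resulting divisibility conditions
to rule out the radii $3$, $7$ and $8$. For $e=1$, Gordon \cite{Gordon} deduced from these conditions that
the size of a ball is squarefree, and that each of its prime divisors has a power close to $n-w$. With a
computer search this excludes $n<2^{250}$. We also recall a recent preprint of Zhang and Zhong \cite{ZZ}
that announces non-existence for several further small radii, among them $e=1$ and $e=2$. We have not been
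able to consult it, and none of our proofs depends on it. To our knowledge the conjecture has remained open
for infinitely many radii.

Our first step resembles the strategy that Bamberg, De Beule and Ihringer \cite{BDI} used for ovoids of polar spaces.
They pair a hypothetical ovoid with a weighted set that is invariant under a well-chosen subgroup and lies in
the complementary eigenspaces. The intersection number is then known in advance, and they look for a case in
which it is not an integer. We pair a perfect code with the orbits of the pointwise stabiliser of a large set
of coordinates (Section \ref{sec:intriguing}). The intersection numbers are those of \cite{ES}: they form a
long stretch of one row of Pascal's triangle, divided by the size $\Phi$ of a ball. We show that for $e\ge2$
they cannot all be integers.

To do so, we first extend Gordon's description of the prime divisors of $\Phi$ to every radius
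(Section \ref{sec:primes}). We then compare it with the factorisation of $\Phi$ given by Lloyd's theorem,
which allows at most $e$ large primes. Too much of $\Phi$ is left to primes with a proper power in one
short interval. Finally, every prime divisor of $e+1$ divides $\Phi$, and this lets us bound the exponents
of those powers by an estimate for linear forms in two logarithms, independently of $n$.

The outcome is that \emph{every perfect $e$-code of a Johnson graph with $e\ge2$ is trivial}
(Sections \ref{sec:four} and \ref{sec:twothree}). No computer search is involved. For $e=1$ our method
falls short of the conjecture. It shows that a non-trivial perfect $1$-code has $\log n<5\cdot10^9$
(Section \ref{sec:one}), so that the conjecture has at most finitely many exceptions altogether.

\section{Preliminary background}

Throughout, $e\ge1$ is the radius, $v:=n-w$, and $\log$ is the natural logarithm. We write $\exp$ for the
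exponential function. The vertices of $J(n,w)$ are called \emph{words}. A ball of radius $e$ has
\[
\Phi:=\sum_{i=0}^e\binom wi\binom vi
\]
words. Taking complements gives an isomorphism from $J(n,w)$ to $J(n,v)$, so the roles of $w$ and $v$ can
be interchanged. Distinct words of a perfect $e$-code are at distance at least $2e+1$. Hence $w,v\ge2e+1$
if the code has more than one word.

The next two lemmas are due to Roos, Martin and Etzion \cite{Roos,Martin,Etzion}. Their proofs are short,
and we give them for completeness.

\begin{lemma}\label{lem:steiner}
Let $\cC$ be a perfect $e$-code of $J(n,w)$ with $|\cC|\ge2$, and let $y\in\{w-e,v-e\}$. Then
\begin{equation}\label{eq:steiner}
(e+1)(e+2)\cdots(e+m)\quad\text{divides}\quad y(y+1)\cdots(y+m-1)
\end{equation}
for $1\le m\le e+1$. Moreover, $y=e+1$ or $y\ge(e+1)(e+2)$.
\end{lemma}

\begin{proof}
By symmetry we may take $y=w-e$. Fix $X_0\in\cC$ and an $(e+1)$-set $B$ disjoint from $X_0$. Let $A$ be
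an $(e+1)$-subset of $X_0$. A codeword $X$ is within distance $e$ of $(X_0\setminus A)\cup B$ if and only
if $|X_0\setminus X|=2e+1$, $A\subseteq X_0\setminus X$ and $B\subseteq X$. So the sets $X_0\setminus X$,
for the codewords $X\supseteq B$ at distance $2e+1$ from $X_0$, form a Steiner system $S(e+1,2e+1,w)$.
Counting its blocks through $e+1-m$ points gives \eqref{eq:steiner}.

Deriving at $e-1$ points yields an $S(2,e+2,y+1)$ with $y/(e+1)$ blocks on each point. If this system has
more than one block, then a point off a given block lies on at least $e+2$ blocks.
\end{proof}

\begin{lemma}\label{lem:anticode}
Let $\cC$ be a perfect $e$-code of $J(n,w)$ with $|\cC|\ge2$. Then
\[
e(w-e)\le(e+1)(v-e-1).
\]
If the inequality is strict, then $(e+1)(e+2)$ divides $(w+1)(w+2)$. Both statements also hold with $w$ and
$v$ interchanged.
\end{lemma}

\begin{proof}
For a $(w+2)$-set $Y$, let $\cA_Y$ be the set of words $X$ with $|X\setminus Y|\le e-1$. Two such words are
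at distance at most $(e-1)+(e+1)=2e$, so $|\cA_Y\cap\cC|\le1$. The average of $|\cA_Y\cap\cC|$ over all $Y$
is $|\cA_Y|/\Phi$. Hence $|\cA_Y|\le\Phi$. If $\cB$ is the ball of radius $e$ about a word contained in $Y$,
then
\begin{align*}
\Phi-|\cA_Y|=|\cB\setminus\cA_Y|-|\cA_Y\setminus\cB|
&=\binom we\binom{v-2}e-\binom w{e+1}\binom{v-2}{e-1}\\
&=\binom we\binom{v-2}{e-1}\left(\frac{v-e-1}e-\frac{w-e}{e+1}\right).
\end{align*}
This proves the inequality.

If it is strict, we can choose $Y$ with $\cA_Y\cap\cC=\varnothing$. For distinct $\alpha,\beta\in Y$, a
codeword $X$ is then within distance $e$ of $Y\setminus\{\alpha,\beta\}$ if and only if $|X\setminus Y|=e$
and $\alpha,\beta\notin X$. So the sets $Y\setminus X$, for the codewords with $|X\setminus Y|=e$, form an
$S(2,e+2,w+2)$. It has $(w+1)(w+2)/((e+1)(e+2))$ blocks.
\end{proof}

For the rest of the paper, \emph{$\cC$ is a non-trivial perfect $e$-code of $J(n,w)$, and $w\le v$.}
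Lemma \ref{lem:anticode}, with $w$ and $v$ interchanged, gives
\begin{equation}\label{eq:roos}
ev\le(e+1)w-2e-1 .
\end{equation}
If $w=2e+1$, then \eqref{eq:roos} forces $v=w$, and $\cC$ is trivial. So Lemma \ref{lem:steiner} shows that
\begin{equation}\label{eq:fisher}
w\equiv v\equiv-1\pmod{e+1}\qquad\text{and}\qquad w\ge e^2+4e+2 .
\end{equation}

\begin{lemma}\label{lem:small}
Let $e\ge2$.
\begin{enumerate}[(a)]
\item Either $w\ge16e+15$, or $(e,w)\in\{(2,26),(3,23),(3,43)\}$.
\item If $e=2$, then $w\equiv v\equiv2\pmod{12}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $y=w-e=(e+1)z$, so that $z\ge e+2$. By \eqref{eq:steiner} with $m=2$, the number $e+2$ divides
$z(z-1)$. Since $v\ge w>2e+1$, the inequality of Lemma \ref{lem:anticode} is strict. As $w+1=(e+1)(z+1)$ and
$w+2\equiv-z\pmod{e+2}$, it follows that $e+2$ divides $z(z+1)$ as well.

(a) If $z\ge15$, then $w\ge16e+15$. If $z\le14$, then the two divisibility conditions leave $z=e+2$ or
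\[
(e,z)\in\{(2,8),(2,12),(3,10),(4,9),(4,12),(5,14)\}.
\]
For $z=e+2$ we have $y\equiv2\pmod{e+3}$, so \eqref{eq:steiner} with $m=3$ says that $e+3$ divides $12$.
Thus $e\in\{3,9\}$, and $e=9$ fails \eqref{eq:steiner} for $m=4$ at the prime $13$. The pairs $(2,12)$,
$(4,9)$, $(4,12)$ and $(5,14)$ fail \eqref{eq:steiner} for $m=3$, at the primes $5$, $7$, $7$ and $2$
respectively. The pairs $(2,8)$, $(3,5)$ and $(3,10)$ remain.

(b) Here $4$ divides both $z(z-1)$ and $z(z+1)$, so $4$ divides $z$ and $w\equiv2\pmod{12}$. Then $3(w-3)$
is odd, so the inequality $2(v-2)\le3(w-3)$ of Lemma \ref{lem:anticode} is strict. Hence the same argument
applies to $v$.
\end{proof}

Besides the theorems of Lucas and Kummer on binomial coefficients, we use three results from number theory.
The first is the case of rational integers in \cite[Corollaire 2]{LMN}.

\begin{theorem}[Laurent, Mignotte, Nesterenko]\label{thm:LMN}
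Let $\alpha_1,\alpha_2\ge2$ be multiplicatively independent integers, and let $b_1,b_2$ be positive
integers. Let $a_i\ge\max\{\log\alpha_i,1\}$ and put $b'=b_1/a_2+b_2/a_1$. Then
\[
\log|b_2\log\alpha_2-b_1\log\alpha_1|\ge-24.34\,\bigl(\max\{\log b'+0.14,\,21\}\bigr)^2a_1a_2 .
\]
\end{theorem}

\begin{theorem}[Ellison \cite{Ellison}]\label{thm:ellison}
For all positive integers $x$ and $y$ with $x\ge28$, we have $|2^x-3^y|>2^x\exp(-x/10)$.
\end{theorem}

\begin{theorem}[Rosser, Schoenfeld \cite{RS}]\label{thm:RS}
For $x>1$, with $\ell$ running over the primes,
\[
\sum_{\ell\le x}\frac1\ell<\log\log x+0.262+\frac1{\log^2x}
\qquad\text{and}\qquad
\log\operatorname{lcm}(1,\dots,\lfloor x\rfloor)<1.04\,x .
\]
\end{theorem}

\section{Intriguing sets of Johnson graphs}\label{sec:intriguing}

We recall some standard facts (see \cite[Chapter 4]{Delsarte} and \cite[\S9.1]{BCN}). The graph $J(n,w)$ is
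distance-regular with intersection numbers $b_i=(w-i)(v-i)$ and $c_i=i^2$. Its adjacency matrix $A$ has the
distinct eigenvalues
\[
\theta_j=(w-j)(v-j)-j=wv-j(n+1-j),\qquad 0\le j\le w .
\]
Let $V_j$ be the eigenspace of $\theta_j$, so that $V_0$ is spanned by the all-ones vector $\one$. For
$d\le w$, the space $V_0\perp\dots\perp V_d$ is spanned by the characteristic vectors of the sets
$\{X:X\supseteq I\}$ with $|I|\le d$.

Let $A_i$ be the distance-$i$ matrix. Summing the three-term recurrence for the $A_i$ shows that
$A_0+\dots+A_m=P_m(A)/(m!)^2$, where $P_m$ is the monic polynomial of degree $m$ given by $P_{-1}=0$,
$P_0=1$ and
\begin{equation}\label{eq:rec}
P_{m+1}(x)=(x-\alpha_m)P_m(x)-m^2b_mP_{m-1}(x),\qquad \alpha_m=m(n-m)-(m+1)^2 .
\end{equation}
Let $\chi$ be the characteristic vector of $\cC$. The next lemma is Lloyd's theorem
\cite{Biggs,Delsarte}.

\begin{lemma}\label{lem:lloyd}
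There are integers $1\le j_1<\dots<j_e\le w$ such that $\theta_{j_1},\dots,\theta_{j_e}$ are the roots of
$P_e$, and $\chi\in V_0\perp V_{j_1}\perp\dots\perp V_{j_e}$. Moreover,
\begin{equation}\label{eq:factor}
(e!)^2\,\Phi=\prod_{t=1}^e j_t\,(n+1-j_t).
\end{equation}
\end{lemma}

\begin{proof}
We have $\chi P_e(A)=(e!)^2\one$. So if $j\ge1$ and $\chi$ has a non-zero component in $V_j$, then
$P_e(\theta_j)=0$. The vectors $\chi A_0,\dots,\chi A_e$ are non-zero and have disjoint supports, and they
lie in the span of the components of $\chi$. Hence $\chi$ has at least $e+1$ non-zero components, and these
account for all roots of $P_e$. Finally, $(e!)^2\Phi=P_e(\theta_0)=\prod_t(\theta_0-\theta_{j_t})$.
\end{proof}

Thus $\cC$ plays the part of an ovoid in \cite{BDI}. The following vectors play the part of the weighted
tight sets.

\begin{definition}
A \emph{weighted antidesign} is a vector orthogonal to $V_{j_1},\dots,V_{j_e}$.
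\end{definition}

\begin{lemma}\label{lem:intersection}
If $\psi$ is a weighted antidesign, then $\chi\psi^\top=\one\psi^\top/\Phi$.
\end{lemma}

\begin{proof}
The component of $\chi$ in $V_0$ is $\one/\Phi$, and $\psi$ is orthogonal to the other components.
\end{proof}

We fix the notation
\[
h:=w-j_1+1\qquad\text{and}\qquad N:=v+h=n+1-j_1 .
\]

\begin{example}\label{ex:orbits}
Let $I$ be a set of at most $w-h$ coordinates. The orbits on words of the pointwise stabiliser of $I$ in
$\mathrm{Sym}(n)$ are the sets $\{X:X\cap I=J\}$ with $J\subseteq I$. Their characteristic vectors are
weighted antidesigns. Consequently, for $h\le x\le w$,
\begin{equation}\label{eq:row}
\Phi\quad\text{divides}\quad\binom Nx\quad\text{and}\quad\binom{v+x}x .
\end{equation}
\end{example}

\begin{proof}
By inclusion and exclusion, these vectors lie in $V_0\perp\dots\perp V_{|I|}$, and $|I|<j_1$. By Lemma
\ref{lem:intersection}, the orbit given by $J$ meets $\cC$ in $\binom{n-|I|}{w-|J|}/\Phi$ words. Take
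$|J|=w-x$, first with $|I|=w-h$ and then with $I=J$.
\end{proof}

These conditions are strong because $h$ is small.

\begin{lemma}\label{lem:roots}
We have $h(h-1)<(4e-3)v$ and $h<2\sqrt{ev}$. Moreover, $\sum_t(w-j_t)\le e\sqrt{ev}$.
\end{lemma}

\begin{proof}
We first show that all roots of $P_e$ are less than $(4e-4)v$. This is clear for $P_1(x)=x+1$. Let $e\ge2$
and $x\ge(4e-4)v$, and put $\rho_m=P_{m+1}(x)/P_m(x)$. Then $\rho_0=x+1>v$. Suppose that $1\le m\le e-1$ and
$\rho_{m-1}\ge mv$. Since $\alpha_m<2mv$ and $b_m\le v^2$, the recurrence \eqref{eq:rec} gives
$\rho_m>x-3mv$. This is at least $(m+1)v$ if $m\le e-2$, and it is positive if $m=e-1$. Hence $P_e(x)>0$.

Put $u_t=w-j_t$. Then
\[
u_t(u_t+1)\le u_t(u_t+v-w+1)=\theta_{j_t}+w .
\]
For $t=1$ this yields $h(h-1)<(4e-3)v$. If $h\ge2\sqrt{ev}$, then $h(h-1)\ge4ev-2\sqrt{ev}\ge(4e-2)v$, a
contradiction.

By \eqref{eq:rec}, the sum of the roots of $P_e$ is $\alpha_0+\dots+\alpha_{e-1}\le e(e-1)v$. Therefore
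$\sum_tu_t^2\le e(e-1)v+ew\le e^2v$, and the last claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{The prime divisors of the size of a ball}\label{sec:primes}

In this section we assume that $w\ge16e+15$.

\begin{lemma}\label{lem:sizes}
We have $4\sqrt{ev}\le w$, $2h<w$ and $N<2w$.
\end{lemma}

\begin{proof}
By \eqref{eq:roos}, $16ev\le16(e+1)w-16(2e+1)$, and this is at most $w^2$ for $w\ge16e+15$. So $2h<w$ by
Lemma \ref{lem:roots}. If $e\ge2$, then $v\le3w/2$ and hence $N<2w$.

If $e=1$, then $\theta_{j_1}=-1$, that is, $(w-j_1)(v-j_1)=j_1-1$. As $w>1$, this implies $j_1<w$. Thus
$h\ge2$ and $v\le2j_1-1$, and so $N\le2w-h+1<2w$.
\end{proof}

For $e=1$, the following proposition is essentially Gordon's \cite{Gordon}.

\begin{proposition}\label{prop:primes}
The number $\Phi$ is squarefree. For each prime $p$ dividing $\Phi$ there is an integer $k_p\ge1$ with
$v<p^{k_p}\le N$.
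\end{proposition}

\begin{proof}
Since $N<2w$, the intervals $[h,w]$ and $[N-w,N-h]$ cover $[h,v]$. So by \eqref{eq:row} and symmetry, $\Phi$
divides $\binom Nx$ for all integers $x\in[h,v]$. Note also that $[h,v]$ contains a multiple of every positive
integer $m\le v$. Indeed, we can take $m$ itself if $m\ge h$, and otherwise one of $h,\dots,2h-1$.

Let $p$ be a prime dividing $\Phi$. Then $p\le N$, so $p^k\le N<p^{k+1}$ for some $k\ge1$. Suppose that
$p^k\le v$, and let $x\in[h,v]$ be a multiple of $p^k$. By Lucas' theorem, $p$ does not divide $\binom Nx$;
a contradiction. Hence $p^k>v$.

Now $p^{k-1}\le N/2<v$, so there is a multiple $x\in[h,v]$ of $p^{k-1}$. When $x$ and $N-x$ are added in base
$p$, a carry can only come from position $k-1$. By Kummer's theorem, $p^2$ does not divide $\binom Nx$.
\end{proof}

We call a prime divisor $p$ of $\Phi$ \emph{small} if $p\le v$, that is, if $k_p\ge2$. Define
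\[
\sigma:=\sum_{p\text{ small and odd}}\frac1{k_p}.
\]

\begin{proposition}\label{prop:master}
For every real number $\tau\ge\sigma$,
\begin{equation}\label{eq:master}
w^{e-\tau}\le2^{e/2+1+\tau}\,(e!)^2 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\Phi'$ be the product of the small primes. A prime $p>v$ dividing $\Phi$ divides no $j_t$. By
\eqref{eq:factor} it divides some $n+1-j_t$, and it equals this number because $n+1-j_t\le N<2p$. As $\Phi$
is squarefree, we obtain $\Phi/\Phi'\le\prod_t(n+1-j_t)$. So \eqref{eq:factor} gives
\[
(e!)^2\,\Phi'\ge j_1j_2\cdots j_e .
\]
By Lemmas \ref{lem:roots} and \ref{lem:sizes}, the numbers $\xi_t=(w-j_t)/w$ lie in $[0,\frac12]$ and their
sum is at most $e/4$. Since $1-\xi\ge4^{-\xi}$ on $[0,\frac12]$, we have
\[
j_1j_2\cdots j_e\ge w^e\,4^{-e/4}=w^e\,2^{-e/2}.
\]
On the other hand, $p\le N^{1/k_p}$ for each small prime $p$. Hence $\Phi'\le2N^\sigma\le2(2w)^\tau$.
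\end{proof}

It remains to bound $\sigma$ from above. Put
\[
c(e):=\frac12\left\lceil\frac{\sqrt e}2\right\rceil+\frac13\left(\left\lceil\frac{e^{1/6}}3\right\rceil-1\right).
\]
Thus $c(e)=\frac12$ for $e\le4$, $c(e)=1$ for $5\le e\le16$, and $c(e)\le2$ for $e\le49$. For $e\ge50$ we have
$c(e)\le\sqrt e/4+1/2+e^{1/6}/9<\sqrt e/2$.

\begin{lemma}\label{lem:count}
For every $K\ge3$, the small odd primes with $k_p\le K$ contribute at most
\[
c(e)+\sum_{3\le\ell\le K}\frac1\ell
\]
to $\sigma$, where $\ell$ runs over the primes.
\end{lemma}

\begin{proof}
Group these primes $p$ according to the least prime factor $\ell$ of $k_p$. Each of them contributes at most
$1/\ell$. For fixed $\ell$, the numbers $p^{k_p/\ell}$ are distinct odd integers in $(v^{1/\ell},N^{1/\ell}]$.
Since $h<2\sqrt{ev}$ and $v>e^2$, the length of this interval is at most
\[
\frac h\ell\,v^{1/\ell-1}<\frac2\ell\sqrt e\;v^{1/\ell-1/2}\le\frac2\ell\,e^{2/\ell-1/2}.
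\]
So there are at most $\lceil\sqrt e/2\rceil$ such integers for $\ell=2$, at most $\lceil e^{1/6}/3\rceil$ for
$\ell=3$, and at most one for $\ell\ge5$.
\end{proof}

So far the exponents are only bounded in terms of $N$. We remove this dependence by exhibiting a prime divisor
of $\Phi$ that depends only on $e$. Put
\[
\mu:=\max\{1,\log(e+1)\}\qquad\text{and}\qquad K_e:=44000\,\mu^2 .
\]

\begin{lemma}\label{lem:anchor}
Let $p_0$ be a prime dividing $e+1$. Then $p_0$ divides $\Phi$, and $k_p<K_e$ for every odd prime
$p\ne p_0$ dividing $\Phi$.
\end{lemma}

\begin{proof}
Each $i\in\{0,\dots,e\}$ is uniquely of the form $p_0i'+i''$ with $0\le i'<(e+1)/p_0$ and $0\le i''<p_0$. By
\eqref{eq:fisher} and Lucas' theorem,
\[
\binom wi\binom vi\equiv\binom{\lfloor w/p_0\rfloor}{i'}\binom{\lfloor v/p_0\rfloor}{i'}
\binom{p_0-1}{i''}^2\pmod{p_0}.
\]
The last factor is $1$ modulo $p_0$. Summing over $i''$ shows that $p_0$ divides $\Phi$.

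Write $k=k_p$ and $k_0=k_{p_0}$, and assume, as we may, that $k\ge3$. Let $\Lambda=k\log p-k_0\log p_0$. Both
$p^k$ and $p_0^{k_0}$ lie in $(v,N]$, so $|\Lambda|<h/v<2\sqrt{e/v}<2v^{-1/4}$. Since $v>N/2\ge p^k/2$, we get
\[
\log|\Lambda|<\tfrac54\log2-\tfrac k4\log p<-\left(\tfrac k4-1\right)\log p .
\]
We apply Theorem \ref{thm:LMN} with $a_1=\mu$ and $a_2=\log p$. From $2^{k_0}\le N<p^{k+1}$ we obtain
\[
b'=\frac{k_0}{\log p}+\frac k\mu<\frac{k+1}{\log2}+k\le3k .
\]
So with $M=\max\{\log k+1.24,\,21\}$ we have $k/4-1<24.34\,\mu M^2$, and hence $k<98\,\mu M^2$. If $M=21$,
then $k<43218\,\mu$. Otherwise $\log k>19.76$, in which case $M^2<\sqrt k/44$ and therefore $k<9\mu^2$.
\end{proof}

\begin{corollary}\label{cor:sigma}
We have $\sigma<c(e)+\log\log K_e$. If $N<3^{29}$, then $\sigma<c(e)+1$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:anchor}, at most one small odd prime has $k_p>K_e$. Lemma \ref{lem:count} and Theorem
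\ref{thm:RS} give
\[
\sigma<c(e)+\log\log K_e+0.262-\frac12+\frac1{\log^2K_e}+\frac1{K_e}<c(e)+\log\log K_e .
\]
If $N<3^{29}$, then $k_p\le28$ for all odd $p$. The reciprocals of the odd primes up to $23$ add up to
$0.9989\ldots<1$.
\end{proof}

\section{The non-existence proof for radius at least four}\label{sec:four}

\begin{theorem}\label{thm:four}
For $e\ge4$, no Johnson graph has a non-trivial perfect $e$-code.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:small} we have $w\ge16e+15$, so Section \ref{sec:primes} applies. We first record a
consequence of \eqref{eq:master}. Let $\sigma\le\tau<e$. Using $w>e^2$ and $e!\le e^{e+1/2}\exp(1-e)$, and
taking logarithms, we find that
\begin{equation}\label{eq:logform}
1.65\,e-2.7-\log e<\tau\log(2e^2).
\end{equation}

\medskip\noindent\textbf{Case 1. $e\ge50$.}
Both $c(e)$ and $\log\log K_e$ are less than $\sqrt e/2$, so we may take $\tau=\sqrt e$. For $e=50$, the left
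side of \eqref{eq:logform} exceeds $75$ and the right side is less than $61$. For $e\ge50$, the derivative of
the left side exceeds $1.6$ and that of the right side is less than $1$. This is a contradiction.

\medskip\noindent\textbf{Case 2. $4\le e\le49$ and $N\ge3^{29}$.}
We have $\log\log K_4<2.5$, and $\log\log K_e<2.6$ for $e\le49$. So Corollary \ref{cor:sigma} allows us to take
$\tau=3e/4$. As $e!\le((e+1)/2)^e\le25^e$, inequality \eqref{eq:master} yields
\[
w^{e/4}\le2^{3e/2}\,25^{2e},\qquad\text{that is,}\qquad w\le2^6\cdot25^8<10^{13}.
\]
However, $w>N/2>3\cdot10^{13}$; a contradiction.

\medskip\noindent\textbf{Case 3. $4\le e\le49$ and $N<3^{29}$.}
Now $\sigma<c(e)+1$.For $e=4$ we take $\tau=3/2$. Then \eqref{eq:master} reads $w^{5/2}\le2^{9/2}\cdot576$, so $w<45$. But $w\ge79$.

For $5\le e\le16$ we take $\tau=2$, and \eqref{eq:master} gives
\[
(16e+15)^{e-2}\le2^{e/2+3}(e!)^2 .
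\]
This is false for $e=5$, where the left side is $857375$ and the right side is less than $652000$. Passing from
$e$ to $e+1$, with $5\le e\le15$, multiplies the left side by
\[
(16e+31)\left(1+\frac{16}{16e+15}\right)^{e-2}>24(e+1),
\]
and the right side by $\sqrt2\,(e+1)^2<24(e+1)$. So the inequality is false throughout the range.

For $17\le e\le49$ we take $\tau=3$. For $e=17$, the left side of \eqref{eq:logform} exceeds $22$ and the right
side is less than $20$. Their difference increases with $e$, and this is the final contradiction.
\end{proof}

\section{The non-existence proofs for radius two and three}\label{sec:twothree}

For these radii Corollary \ref{cor:sigma} is too weak, and we look at $\Phi$ modulo $2$ and $4$ instead. The
case $e=3$ is a theorem of Etzion and Schwartz \cite{ES}. We include a proof so that our main result does not
depend on it.

\begin{proposition}\label{prop:three}
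No Johnson graph has a non-trivial perfect $3$-code.
\end{proposition}

\begin{proof}
By \eqref{eq:fisher} we can write $w=4\alpha+3$ and $v=4\beta+3$. Then $\binom w2\equiv2\alpha+3$ and
$\binom w3\equiv2\alpha+1$ modulo $4$, and likewise for $v$. Hence
\[
\Phi\equiv1+9+(2\alpha+3)(2\beta+3)+(2\alpha+1)(2\beta+1)\equiv0\pmod4 .
\]
By Proposition \ref{prop:primes} and Lemma \ref{lem:small}, we must have $w\in\{23,43\}$.

If $w=23$, then $v\le28$ by \eqref{eq:roos}, and $h\le16$ by Lemma \ref{lem:roots}; we put $x=16$. If $w=43$, then
$v\le55$ and $h\le22$; we put $x=32$. In both cases $h\le x\le w$ and $x\le v<2x$. So adding $x$ to $v$ in base
$2$ produces exactly one carry, and $4$ does not divide $\binom{v+x}x$. This contradicts \eqref{eq:row}.
\end{proof}

\begin{proposition}\label{prop:two}
No Johnson graph has a non-trivial perfect $2$-code.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:small}, $w\equiv v\equiv2\pmod{12}$, and $w=26$ or $w\ge47$. If $w=26$, then \eqref{eq:roos}
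forces $v=26$. So $\Phi=42\cdot2531$, and the prime $2531$ does not divide the number $\binom{52}{26}$ of words.
Hence $w\ge47$, and Section \ref{sec:primes} applies.

The number $\Phi=1+wv+\binom w2\binom v2$ is even, because $\binom w2$ and $\binom v2$ are odd. By Lemma
\ref{lem:anchor} it is also divisible by $3$. So with $x=k_2$ and $y=k_3$, Proposition \ref{prop:primes} gives
\begin{equation}\label{eq:23}
|2^x-3^y|<h<2\sqrt{2v}<2^{(x+3)/2}.
\end{equation}
Theorem \ref{thm:ellison} rules out $x\ge28$, and the table in the appendix rules out $9\le x\le27$. Therefore
$v<256$ and $N<512<3^6$. Thus $k_p\le5$ for all odd $p$, and Lemma \ref{lem:count} gives
$\sigma\le\frac12+\frac13+\frac15=\frac{31}{30}$. Now \eqref{eq:master} reads $w^{29/30}\le2^{151/30}$, so $w<38$.
This is a contradiction.
\end{proof}

Together with Theorem \ref{thm:four}, these propositions give our main result.

\begin{theorem}\label{thm:main}
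Let $e\ge2$. Then every perfect $e$-code of a Johnson graph $J(n,w)$ is either a single word, or a pair of
complementary words with $n=2w$ and $w=2e+1$.
\end{theorem}

\section{A bound for radius one}\label{sec:one}

For $e=1$, inequality \eqref{eq:master} only says that $\sigma$ is not much smaller than $1$, and our bounds do
not contradict this. We use the explicit form of the root of $P_1$ instead.

\begin{theorem}\label{thm:one}
If $J(n,w)$ has a non-trivial perfect $1$-code, then $\log n<5\cdot10^9$.
\end{theorem}

\begin{proof}
By \eqref{eq:roos} we may assume that $w\ge31$, so Section \ref{sec:primes} applies. Put $j=j_1$, $u=w-j=h-1$ and
$b=v-j$. Then $1\le u\le b$, and
\[
j=ub+1,\qquad N=j+u+b+1,\qquad \Phi=jN .
\]
So $j$ is squarefree, and $N-u\le p^{k_p}\le N$ for each prime $p$ dividing $j$. With $s=\sum_{p\mid j}1/k_p$,
this gives $(N-u)^s\le j\le N^s$. As $j<N-u$, we have $s<1$. Moreover,
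\[
(1-s)\log N\le\log\frac Nj\le\frac{u+b+1}{ub+1}\le\frac3u .
\]
Let $L=\operatorname{lcm}(1,\dots,44000)$. By Lemma \ref{lem:anchor}, $\Phi$ is even and $k_p$ divides $L$ for
every odd prime $p$ dividing $\Phi$. Hence $1-s\ge1/(k_2L)$. Since $\log N\ge k_2\log2$, it follows that $u<5L$.

The number $j>w/2$ is squarefree, so it has an odd prime divisor $p$. Write $p^{k_p}=v+r$ with $1\le r\le u+1$.
Then $p$ divides $b+r$, and so it divides $u(b+r)-j=ur-1$. If $ur=1$, then $p^{k_p}=2b+2$ is even, which is
absurd. Thus $p<u(u+1)<30L^2$, and
\[
n<2N<4p^{k_p}<4\,(30L^2)^{44000}.
\]
By Theorem \ref{thm:RS} we have $\log L<45760$, and the claim follows.
\end{proof}

\begin{corollary}
The Johnson graphs contain at most finitely many non-trivial perfect codes, and all of them have radius one.
\end{corollary}

\begin{remark}
We have not tried to optimise the constant in Theorem \ref{thm:one}, and it lies far beyond the range $n<2^{250}$
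covered in \cite{Gordon}. So the case $e=1$ is not settled here. By Theorem \ref{thm:main}, Delsarte's conjecture
is equivalent to that case. In particular, the full conjecture would follow from Theorem \ref{thm:main} and the
result for $e=1$ that we recall from \cite{ZZ}.
\end{remark}

\appendix

\section{The powers of $2$ and $3$ used for radius two}

The table lists $\delta(x)=\min_y|2^x-3^y|$ for $9\le x\le27$. In each case $\delta(x)>2^{(x+3)/2}$, so
\eqref{eq:23} has no solution in this range.

\begin{center}
\begin{tabular}{rr@{\qquad}rr@{\qquad}rr@{\qquad}rr}
\toprule
$x$&$\delta(x)$&$x$&$\delta(x)$&$x$&$\delta(x)$&$x$&$\delta(x)$\\
\midrule
9&217&14&3299&19&7153&24&2428309\\
10&295&15&13085&20&517135&25&9492289\\
11&139&16&6487&21&502829&26&24062143\\
12&1909&17&46075&22&588665&27&5077565\\
13&1631&18&84997&23&3605639&&\\
\bottomrule
\end{tabular}
\end{center}

\begin{thebibliography}{10}

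\bibitem{BDI}
J.~Bamberg, J.~De~Beule, and F.~Ihringer.
\newblock New non-existence proofs for ovoids of {H}ermitian polar spaces and hyperbolic quadrics.
\newblock arXiv:1502.01926, 2015.

\bibitem{Bannai}
E.~Bannai.
\newblock Codes in bipartite distance-regular graphs.
\newblock {\em J. London Math. Soc. (2)}, 16:197--202, 1977.

\bibitem{Biggs}
N.~Biggs.
\newblock Perfect codes in graphs.
\newblock {\em J. Combin. Theory Ser. B}, 15:289--296, 1973.

\bibitem{BCN}
A.~E. Brouwer, A.~M. Cohen, and A.~Neumaier.
\newblock {\em Distance-regular graphs}.
\newblock Springer-Verlag, Berlin, 1989.

\bibitem{Chihara}
L.~Chihara.
\newblock On the zeros of the {A}skey--{W}ilson polynomials, with applications to coding theory.
\newblock {\em SIAM J. Math. Anal.}, 18:191--207, 1987.

\bibitem{Delsarte}
P.~Delsarte.
\newblock An algebraic approach to the association schemes of coding theory.
\newblock {\em Philips Res. Rep. Suppl.}, 10, 1973.

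\bibitem{Ellison}
W.~J. Ellison.
\newblock On a theorem of {S}. {S}ivasankaranarayana {P}illai.
\newblock {\em S\'eminaire de Th\'eorie des Nombres de Bordeaux}, 1970--1971, Exp. 12.

\bibitem{Etzion}
T.~Etzion.
\newblock On the nonexistence of perfect codes in the {J}ohnson scheme.
\newblock {\em SIAM J. Discrete Math.}, 9:201--209, 1996.

\bibitem{ES}
T.~Etzion and M.~Schwartz.
\newblock Perfect constant-weight codes.
\newblock {\em IEEE Trans. Inform. Theory}, 50:2156--2165, 2004.

\bibitem{Gordon}
D.~M. Gordon.
\newblock Perfect single error-correcting codes in the {J}ohnson scheme.
\newblock {\em IEEE Trans. Inform. Theory}, 52:4670--4672, 2006.

\bibitem{Hammond}
P.~Hammond.
\newblock On the non-existence of perfect and nearly perfect codes.
\newblock {\em Discrete Math.}, 39:105--109, 1982.

\bibitem{LMN}
M.~Laurent, M.~Mignotte, and Y.~Nesterenko.
\newblock Formes lin\'eaires en deux logarithmes et d\'eterminants d'interpolation.
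\newblock {\em J. Number Theory}, 55:285--321, 1995.

\bibitem{Martin}
W.~J. Martin.
\newblock {\em Completely regular subsets}.
\newblock PhD thesis, University of Waterloo, 1992.

\bibitem{Roos}
C.~Roos.
\newblock A note on the existence of perfect constant weight codes.
\newblock {\em Discrete Math.}, 47:121--123, 1983.

\bibitem{RS}
J.~B. Rosser and L.~Schoenfeld.
\newblock Approximate formulas for some functions of prime numbers.
\newblock {\em Illinois J. Math.}, 6:64--94, 1962.

\bibitem{Tietavainen}
A.~Tiet\"av\"ainen.
\newblock On the nonexistence of perfect codes over finite fields.
\newblock {\em SIAM J. Appl. Math.}, 24:88--96, 1973.

\bibitem{ZZ}
X.~Zhang and W.~Zhong.
\newblock Preprint on the non-existence of perfect codes in the {J}ohnson scheme (cited from memory).

\end{thebibliography}

\end{document}
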